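\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\newtheorem{thm0}{Theorem}[section]
\newtheorem{conj0}[thm0]{Conjecture}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Wh}{Wh}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathcal R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cW}{\mathcal W}
\newcommand{\sD}{\mathscr D}
\newcommand{\bH}{\mathbf H}
\newcommand{\be}{\mathbf e}
\newcommand{\sP}{\mathsf P}
\newcommand{\sT}{\mathsf T}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fn}{\mathfrak n}
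\newcommand{\fp}{\mathfrak p}
\newcommand{\ft}{\mathfrak t}
\newcommand{\St}{\mathrm{St}}
\newcommand{\palg}{\pi_{\rm alg}}
\newcommand{\hot}{\widehat\otimes}

\title[The $\Ext^1$ conjecture in the Steinberg case]{The local part of the locally analytic $\Ext^1$ conjecture in the Steinberg case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the two local assertions of the Breuil--Ding conjecture on the locally analytic $\Ext^1$ for the Steinberg representation of $\GL_n(\Qp)$, for every $n$, every simple root and every weight. They were known for $n\le 3$. We also prove, for all split groups, the conjecture of Breuil and Ding on the representability and exactness of their functors $F_\alpha$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

For $\GL_2(\Qp)$, the $p$-adic Langlands correspondence is realised by Colmez's exact functor to $(\varphi,\Gamma)$-modules. In \cite{BD}, Breuil and Ding attach to each simple root $\alpha$ of a split reductive group a functor $F_\alpha$ of the same kind on locally analytic representations. They use it to give a functorial form to Breuil's $\Ext^1$ conjecture \cite{Br}. We prove here the local part of their conjecture for the Steinberg representation of $\GL_n(\Qp)$.

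We first recall the statement. Let $E$ be a finite extension of $\Qp$ and $\R$ the Robba ring over $E$. Fix integers $h_1>\dots>h_n$ and an $n$-dimensional Frobenius-semisimple Weil--Deligne representation $W$. Let $\mathcal D$ be the $p$-adic differential equation of $W$ and $D_{\rm dR}$ its de Rham module. Let $V_\mu$ be the algebraic representation of highest weight $\mu=(h_i-n+i)_i$ (this weight is $-\lambda$ in \cite{BD}), and put $\palg=V_\mu\otimes\pi^\infty(W)$. For $\alpha=e_j-e_{j+1}$ and a weight $\nu$, let $\nu_\xi$ be the character $a\mapsto a^{\nu_1+\dots+\nu_j}$ of $\Qp^\times$. Put
\[
k_\alpha=h_j-h_{j+1},\qquad s=(n-j)+\dots+(n-1),\qquad
\Delta_\alpha=\wedge^j\mathcal D^\vee\otimes\R(\mu_\xi^{-1}|\cdot|^s).
\]
The module denoted $D_\alpha(\lambda,W)$ in \cite[\S5.3]{BD} is $t^{k_\alpha}\Delta_\alpha$. By \cite[Prop.~5.1.2 and \S5.3]{BD} there is a natural isomorphism
\begin{equation}\label{eq:dR}
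\Ext^1_{(\varphi,\Gamma)}\big(\R(\mu_\xi^{-1})/t^{k_\alpha},\,t^{k_\alpha}\Delta_\alpha\big)\simeq\wedge^{n-j}D_{\rm dR}.
\end{equation}
For a locally analytic representation $\pi$, $F_\alpha(\pi)$ is a functor on generalised $(\varphi,\Gamma)$-modules (see \S\ref{ss:char}). We say that it is \emph{represented by} $D$, and write $D=D_\alpha(\pi)$, if it is isomorphic to $E_\infty(\chi_\mu)\otimes_E\Hom_{(\varphi,\Gamma)}(D,-)$. Here $E_\infty=E(\mu_{p^\infty})$ and $\chi_\mu$ is a fixed power of the cyclotomic character. For example, $D_\alpha(\palg)=\R(\mu_\xi^{-1})/t^{k_\alpha}$ by \cite[Thm.~1.3]{BD}.

\begin{conj0}[{\cite[Conj.~1.4 and 5.3.1]{BD}}]\label{conj}
For each simple root $\alpha$ there is an admissible locally analytic representation $\pi^\alpha$ of finite length, depending only on $\mu$, $W$ and $\alpha$, such that:

(i) $F_\alpha(\pi^\alpha)$ is represented by $t^{k_\alpha}\Delta_\alpha$;

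(ii) $F_\alpha(\pi)$ is representable for every extension $\pi$ of $\pi^\alpha$ by $\palg$, and $D_\alpha$ induces an isomorphism from $\Ext^1_{\GL_n(\Qp)}(\pi^\alpha,\palg)$ onto the left side of \eqref{eq:dR};

(iii) the extensions that occur in spaces of $p$-adic automorphic forms are those given by the last step of the Hodge filtration on $\wedge^{n-j}D_{\rm dR}$.
\end{conj0}

For $n=2$ this is settled by \cite[Thm.~1.6]{BD} and \cite{Di}. For $n\ge3$, Breuil and Ding prove (i) and (ii) in the generic crystalline case \cite[Thm.~1.5]{BD}. Their hardest result is the case where $n=3$ and $\pi^\infty(W)$ is a twist of the Steinberg representation \cite[Thm.~1.7]{BD}. The Steinberg case in higher rank has since been studied by Breuil and Qian \cite{BQ}, who construct finite length representations related to the Drinfeld space, and by Qian \cite{Qi} and He \cite{He}, who use higher $\Ext$ groups to describe $\mathcal L$-invariants. As far as we know, (i) and (ii) have remained open in the Steinberg case for every $n\ge4$.

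\begin{thm0}[Theorem \ref{thm:main}]\label{intro:main}
Let $n\ge2$ and assume that $N^{n-1}\neq0$ on $W$. Then (i) and (ii) of Conjecture \ref{conj} hold for every $p$, all $h_1>\dots>h_n$ and every simple root $\alpha=e_j-e_{j+1}$. In particular $F_\alpha$ induces an isomorphism
\[
\Ext^1_{\GL_n(\Qp)}(\pi^\alpha,\palg)\simeq\wedge^{n-j}D_{\rm dR}.
\]
\end{thm0}

Let $\cC_{\mu,\alpha}$ be the category called $C_{\lambda,\alpha}$ in \cite[\S4.1]{BD}. Its objects have finite length, and their constituents are Orlik--Strauch representations with highest weights $w\cdot\mu$, where $w\in\{1,s_\alpha\}$ for the generic constituents. Our $\pi^\alpha$ lies in $\cC_{\mu,\alpha}$, as predicted in \cite[Rem.~5.3.2(iii)]{BD}. The first ingredient of the proof is an exactness statement on this category.

\begin{thm0}[Theorem \ref{thm:exact} and Corollary \ref{cor:413}]\label{intro:exact}
Conjecture 4.1.3 of \cite{BD} holds for all the groups for which it is stated, and without its torsion-freeness hypothesis. Namely, let $0\to\pi''\to\pi\to\pi'\to0$ be an exact sequence of locally analytic representations of compact type, with $\pi''$ irreducible in $\cC_{\mu,\alpha}$. Assume that $F_\alpha(\pi')$ is representable and that $\Hom(D_\alpha(\pi''),D_\alpha(\pi'))=0$. Then $F_\alpha(\pi)$ is representable, and the sequence $0\to D_\alpha(\pi')\to D_\alpha(\pi)\to D_\alpha(\pi'')\to0$ is exact.
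\end{thm0}

The conjecture was known for $\GL_2$, for $\GL_3$ and for locally algebraic $\pi''$ \cite[Thms.~4.1.5, 4.1.6]{BD}. Aoki \cite{Ao} recently proved a general pro-representability theorem, and representability for certain representations arising in the crystalline case. Our proof views $F_\alpha$ as a Whittaker functor for a generic character with values in rings of functions on closed annuli. Its derived functors can then be computed stalk by stalk on the flag variety.

To construct $\pi^\alpha$, we use graded representations of $\GL_n(\Qp)$ with an equivariant action of the Weyl algebra in $n$ variables. The simple objects we need are indexed by Motzkin paths, and we glue them along a distributive lattice of such paths. The obstructions reduce to a single one, which vanishes because of a Clifford relation on Whittaker coinvariants (\S\ref{s:paths}). The same relation, applied to a deformation, computes the monodromy operator (\S\ref{ss:wall}). This gives the exterior power of $\mathcal D$ at a singular weight, and a de Rham complex brings us back to the weight $\mu$ (\S\ref{ss:end}). The highest weights that occur, and the use of wall-crossing in this setting, already appear in \cite{BQ}.

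We do not prove the global assertion (iii), and we do not treat other $W$. For $n=3$ we do not compare our representation with that of \cite{Br}.

We end with some notation. Algebraic groups and their $\Qp$-points are denoted by the same letter, and Lie algebras by gothic letters. We fix a Borel subgroup $B=TN$, upper triangular for $\GL_n$. A standard parabolic is written $P=LN_P$, its opposite $P^-$, and $N_L=N\cap L$. Inductions are unnormalised. We put $E_m=E(\mu_{p^m})$ and write $\varepsilon$ for the cyclotomic character. A $(\varphi,\Gamma)$-module ``over $E_\infty$'' is one defined over some $E_m$. For $M$ in $\mathcal O^{\fp}_{\rm alg}$ with restricted dual $M^*$, and $\sigma$ a smooth representation of $L$ of finite length, we put $\cF_P(M,\sigma)=\cF^G_{P^-}(M^*,\sigma)$. By \cite{OS}:
\begin{itemize}
\item this functor is covariant and exact in both variables;
\item it equals $(\Ind_{P^-}^GV\otimes\sigma)^{\rm an}$ when $M^*=U(\fg)\otimes_{U(\fp^-)}V^*$;
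\item it is unchanged when $P$ is enlarged and $\sigma$ is induced accordingly;
\item it is irreducible when $M=L(\nu)$ is simple, $P$ is maximal for $\nu$ and $\sigma$ is irreducible.
\end{itemize}
It also commutes with tensor products by algebraic representations of $G$. We let $\cC$ be the category of admissible representations of finite length whose constituents are of this form. We write $\Wh(\sigma)$ for the finite-dimensional $E_\infty$-space of Whittaker coinvariants of $\sigma$, and call $\sigma$ and $\cF_P(L(\nu),\sigma)$ \emph{generic} if it is non-zero.

\section{The functor $F_\alpha$ as a Whittaker functor}\label{s:F}

We prove Theorem \ref{intro:exact}. In this section $G$ is split connected reductive with connected centre. As in \cite[\S3.1]{BD}, $p$ satisfies the assumption of \cite{OS}, which is empty for $\GL_n$.

\subsection{A generic character with analytic coefficients}\label{ss:char}

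We rewrite $F_\alpha$ with Banach coefficients and extend it to a cohomological functor.

We recall the data of \cite[\S2]{BD}. Let $n_\gamma:\Qp\to N_\gamma$ be the root subgroups and write $N=N^\alpha\rtimes N_\alpha$. The character $\eta:N^\alpha\to E_\infty^\times$ is smooth, and non-trivial on $N_\beta$ for each simple $\beta\ne\alpha$. The compact open subgroups $N_m^\alpha$ exhaust $N^\alpha$. Let $\xi$ be the fundamental cocharacter of $\alpha$, let $\xi'$ be the sum of the other ones, and let $h\in\ft$ be the derivative of $\xi'$. Thus $\alpha(h)=0$, and $\gamma(h)>0$ for the other positive roots.

For a locally analytic representation $\pi$ of $B$ of compact type, put $\pi_m=(\pi\otimes E_m(\eta^{-1}))^{N_m^\alpha}$. Then
\[
F_\alpha(\pi)(D)=\varinjlim_{r,m}\Hom_{\psi,\Gamma}(\pi_m^\vee,D_r\otimes E_m).
\]
The transition maps in $m$ come from averaging. The group $n_\alpha(\Z_p)$ gives the $\R^+$-module structure on $\pi_m^\vee$, and $\Gamma$ acts through $\xi$. The operator $\psi$ is the transpose of $\sum n\xi(p)$, the sum being over $N_m^\alpha/\xi(p)N_m^\alpha\xi(p)^{-1}$.\footnote{Taking the average instead of the sum twists all the modules below by one fixed unramified character. The sum is the normalisation for which the formula of \cite[Thm.~1.3(ii)]{BD} holds as written, see \eqref{eq:rank1}.} An element $g\in{\rm Gal}(E_\infty/E)$ acts by $\xi'(\varepsilon(g))\otimes g$, and $\chi_\mu=\varepsilon^{\mu(h)}$. The definition extends at once to modules $D$ over $E_\infty$.

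For $J=[r,r']$, let $\R_m^J$ be the ring of analytic functions over $E_m$ on the annulus $p^{-1/r}\le|X|\le p^{-1/r'}$, and let $D^J$ be the corresponding base change of $D_r$. Fix $r_0>p-1$, and let $J$ be one of $J_1=[r_0,pr_0]$, $J_0=[r_0,r_0]$ and $pJ_0$. Put
\[
A_J=\varinjlim_{k,m}\R_m^{p^kJ},\qquad D_J=\varinjlim_{k,m}D^{p^kJ},
\]
with transition maps $\varphi$ in $k$. The ring $A_J$ is a union of principal ideal domains along finite free maps. The rule $a\mapsto\varphi^{-k}((1+X)^{p^ka})$ defines a character $a\mapsto[a]$ from $\Qp$ to $A_J^\times$, with derivative $t$. Let $\Psi:N\to A_J^\times$ be the character equal to $\eta^{-1}$ on $N^\alpha$ and such that $\Psi(n_\alpha(a))=[a]$.

A finitely presented $A_J$-module $C$ is a colimit of Banach modules $C_{k,m}$, and $N$ acts on it through $\Psi$. Put
\[
\pi\hot C=\varinjlim\Hom_{\rm cont}(\pi^\vee,C_{k,m}),\qquad
\bH^i(\pi,C)=H^i(\fn,\pi\hot C)_N .
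\]
The action of $N$ on $H^i(\fn,\pi\hot C)$ is smooth. Indeed, if $v$ is a cocycle and $a$ is small, then $n_\gamma(a)v-v=\mathfrak x_\gamma v'$, where $\mathfrak x_\gamma$ is the root vector and $v'=\sum_{i\ge1}a^i\mathfrak x_\gamma^{i-1}v/i!$ is a cocycle. By Hahn--Banach, $\pi\mapsto\pi\hot C$ is exact. Hence $\bH^\bullet(-,C)$ is a $\delta$-functor, and $\bH^0(\pi,-)$ is left exact.

The element $h$ acts on $\bH^i(\pi,C)$, through $\pi$ and $\fn$. A superscript $\kappa$ will denote the generalised eigenspace of $h$ for the eigenvalue $\kappa\in\Z$.

Let $\sigma_a$ be the element of $\Gamma$ attached to $a\in\Z_p^\times$, and let $\sigma_p=\varphi:D_{J_0}\xrightarrow{\sim}D_{pJ_0}$. We let $a$ act on the groups $\bH^0(\pi,D_J)$ by
\begin{equation}\label{eq:act}
|\det({\rm Ad}\,\xi(a)\,|\,\fn)|^{-1}\;\xi(a)\otimes\sigma_a .
\end{equation}

\begin{lem}\label{lem:F}
$F_\alpha(\pi)(D)$ is the space of $\Gamma$-invariant $v\in\bH^0(\pi,D_{J_1})$ such that the operator \eqref{eq:act} for $a=p$ sends $v|_{J_0}$ to $v|_{pJ_0}$.
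\end{lem}

\begin{proof}
Let $K_m=N_m^\alpha\rtimes n_\alpha(\Z_p)$. A continuous $\R^+$-linear map $f:\pi_m^\vee\to D_r\otimes E_m$ is a compatible family of $K_m$-invariant vectors $v_{J'}\in\Hom_{\rm cont}(\pi^\vee,D^{J'})$, for compact intervals $J'\subset[r,\infty)$. Write $v_{pJ'}=\sum_{i<p}(1+X)^i\varphi(w_i)$, so that $w_0=\psi(v_{pJ'})$. Invariance under $n_\alpha(1)$ gives $w_i=n_\alpha(i)w_0$, where $n_\alpha(i)$ acts on $\pi$ only. Therefore $f$ commutes with $\psi$ if and only if
\[
v_{pJ'}=\sum_{n\in K_m/\xi(p)K_m\xi(p)^{-1}}n\,(\xi(p)\otimes\varphi)\,v_{J'}
\]
for all $J'$. By gluing, such a family amounts to a vector $v_{[r,pr]}$ satisfying this relation for $J'=[r,r]$.

Take $r=p^kr_0$, and transport $v_{[r,pr]}$ to $\pi\hot D_{J_1}$ by the $(-k)$-th power of \eqref{eq:act}. The transition maps in $k$ and $m$ become the averages over the groups $\xi(p)^{-k}K_m\xi(p)^k$. These groups exhaust $N$, so the colimit is the space of $N$-coinvariants. Finally, $\Gamma$ is topologically finitely generated, so all our conditions pass to the colimit.
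\end{proof}

\subsection{Parabolic inductions}

We show that only the open cell contributes to $\bH^\bullet$. The use of a simple root below follows \cite[\S3.6]{BD} and the smooth case \cite{Ro}.

\begin{prop}\label{prop:cell}
Let $V$ be a finite-dimensional algebraic representation of $P^-$, let $\sigma$ be a smooth representation of $L$ of finite length, and let $\pi=(\Ind_{P^-}^GV\otimes\sigma)^{\rm an}$. Integration over $N_P$ gives
\[
\bH^i(\pi,C)\simeq\big(H^i(\fn_L,V\otimes C)\otimes\sigma\big)_{N_L}.
\]
The same holds if $C$ is tensored with an algebraic representation of $N$.
\end{prop}

\begin{proof}
The complex $\wedge^\bullet\fn^*\otimes(\pi\hot C)$ consists of the global sections of a complex of sheaves of locally analytic functions on the profinite space $P^-\backslash G$. Its cohomology is therefore the space of sections of the cohomology sheaves $\mathcal H^i$. By \cite[\S\S1--2]{BZ1}, this space has a filtration indexed by the $N$-orbits. The graded pieces are the smooth compact inductions of the stalks $\mathcal H^i_w$ from the stabilisers $N_w=N\cap w^{-1}P^-w$. Their coinvariants are $(\mathcal H_w^i)_{N_w}$.

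Suppose that the orbit of $w$ is not open. Then $w^{-1}Pw$ does not contain $B$, so $N_\gamma\subset w^{-1}N_{P^-}w$ for some simple root $\gamma$. Choose $a$ such that $c=\Psi(n_\gamma(a))$ satisfies $c-1\in A_J^\times$. For $\gamma=\alpha$ one can take $a=1$. The element $n_\gamma(a)$ acts trivially on $\sigma$. It acts on the stalk of the complex by $c\,u(a)$, where $u(a)$ comes from an algebraic action of $\mathbb G_a$ fixing the point $w$.

Let $f$ be a germ and let $R>1$. On a small enough polydisc around $w$, the map $b\mapsto u(ab)f$ is given by a power series converging for $|b|\le R$. Hence $(u(a)-1)^if=O(R^{-i})$ in the Banach space of that polydisc. As $R$ is arbitrary, the operator
\[
c\,u(a)-1=(c-1)+c\,(u(a)-1)
\]
is inverted on the stalk by a geometric series. Thus $(\mathcal H^i_w)_{N_w}=0$.

At $w=1$, the Poincar\'e lemma for germs on $N_P$ and the Hochschild--Serre spectral sequence give $\mathcal H_1^i=H^i(\fn_L,V\otimes C)\otimes\sigma$.
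\end{proof}

We call a functor $\cG$ on finitely presented $A_J$-modules \emph{effaceable} if every element of $\cG(C)$ is killed by some injection $C\hookrightarrow C'$.

\begin{lem}\label{lem:simple}
Let $\pi=\cF_P(L(\nu),\sigma)$, with $P$ maximal for $\nu$ and $\sigma$ of finite length. Put $\kappa=\nu(h)$ and $d=\dim\Wh(\sigma)$.

(i) On $\bH^\bullet(\pi,C)$, the operator $h$ is killed by a polynomial whose roots are integers $\le\kappa$. It equals $\kappa$ on $\bH^0(\pi,C)$.

(ii) The functor $\bH^1(\pi,-)^\kappa$ is effaceable, and $\bH^0(\pi,-)=\Hom_{A_J}(D_J,-)$. Here $D_J\simeq A_J^d$ if $\alpha$ is not a root of $L$, and $D_J\simeq(A_J/t^k)^d$ with $k=\langle\nu,\alpha^\vee\rangle+1$ otherwise.
\end{lem}

\begin{proof}
Embed $\pi$ in $\pi_1=(\Ind_{P^-}^GV\otimes\sigma)^{\rm an}$, where $V$ is irreducible of highest weight $\nu$. The top $h$-eigenspace of the generalised Verma module is simple over the $\mathfrak{sl}_2$ of $\alpha$. So the constituents of $\pi_1/\pi$ have highest weights $\nu'$ linked to $\nu$, with $\nu'(h)<\kappa$. By induction within the linkage class, it suffices to treat $\pi_1$.

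Assertion (i) follows from Proposition \ref{prop:cell}. If $\alpha$ is not a root of $L$, the $\kappa$-part is $\nu\otimes\Wh(\sigma)\otimes C$ in degree $0$, which gives (ii).

Otherwise the $\kappa$-part is computed by the operator $\mathfrak x_\alpha+t$ on $E[\mathfrak x_\alpha]/(\mathfrak x_\alpha^k)\otimes C$. Its kernel is $C[t^k]$ and its cokernel is $C/t^kC$. On both, $n_\alpha(a)$ acts by the smooth character $[a]\exp(-at)$. Now $A_J/t=C^\infty(Y,E_\infty)$, where $Y$ is a finite union of free $\Gamma$-orbits of non-trivial smooth characters of $\Qp$, and $A_J/t^k=(A_J/t)[t]/t^k$. The module $(\sigma\otimes A_J/t)_{N_L}$ is a smooth $\Gamma$-equivariant sheaf on $Y$ with stalks $\Wh(\sigma)$, so it is free of rank $d$. Hence $\bH^0\simeq C[t^k]^d$ and $(\bH^1)^\kappa\simeq(C/t^kC)^d$, naturally in $C$. The last functor is effaceable because $A_J$ is a domain.
\end{proof}

In the first case $\xi$ is central in $L$, and the factor in \eqref{eq:act} cancels the modulus of the integration. The modules $D_J$ therefore come from the $(\varphi,\Gamma)$-module
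\begin{equation}\label{eq:rank1}
\R\otimes_E(\nu\otimes\Wh(\sigma))^*,
\end{equation}
where $\Qp^\times$ acts on the second factor through $\xi$.

\subsection{Representability and exactness}

We glue the modules of Lemma \ref{lem:simple}. Let $\cC_{\le\kappa}\subset\cC$ consist of the objects whose constituents have highest weights $\nu$ with $\nu(h)\le\kappa$.

\begin{prop}\label{prop:ext}
Let $0\to\pi''\to\pi\to\pi'\to0$ be an exact sequence of compact type representations of $B$, with $\pi''$ an irreducible object of $\cC_{\le\kappa}$. Let $D'$ be a generalised $(\varphi,\Gamma)$-module over $E_\infty$, and let $u'\in F_\alpha(\pi')(D')^\kappa$. Put
\[
\cG(C)=\{(v,f)\in\bH^0(\pi,C)^\kappa\times\Hom(D'_J,C):\ v\text{ maps to }f(u')\}.
\]
Then the modules $D''_J$ representing $\bH^0(\pi'',-)^\kappa$ come from a generalised $(\varphi,\Gamma)$-module $D''$. Moreover, there are an extension $0\to D'\to D\to D''\to0$ and an element $u\in F_\alpha(\pi)(D)^\kappa$ that induce $\Hom(D_J,-)\simeq\cG$ for the three intervals $J$.
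\end{prop}

\begin{proof}
\textbf{Step 1.} We represent $\cG$. It is left exact, and there is an exact sequence
\[
0\to\Hom(D''_J,C)\to\cG(C)\to\Hom(D'_J,C)\to\bH^1(\pi'',C)^\kappa .
\]
Here we use that $h$ is killed by a polynomial on $\bH^\bullet(\pi'',C)$. By effaceability, some injection $D'_J\hookrightarrow C_0$ lifts to an element $g\in\cG(C_0)$. The image of $g$ in $\cG(C_0/D'_J)$ comes from a map $D''_J\to C_0/D'_J$. Let $D_J$ be the fibre product of $C_0$ and $D''_J$ over $C_0/D'_J$. It is an extension of $D''_J$ by $D'_J$.

By left exactness, $g$ and ${\rm id}_{D''_J}$ define an element of $\cG(D_J)$. The resulting map $\Hom(D_J,-)\to\cG$ is compatible with the exact sequence above, hence injective. Let $g'\in\cG(C)$. Embed $C$ in a module $C_1$ such that the component $D'_J\to C_1$ of $g'$ extends to $D_J$. Then $g'$ comes from a map $D_J\to C_1$. By injectivity this map is zero modulo $C$. So $\Hom(D_J,-)\simeq\cG$.

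\textbf{Step 2.} We construct $D$ and $u$. The same argument, applied first with $\pi'=0$, constructs $D''$.

The natural maps $D_J\to D_{J_1}\otimes A_J$ are isomorphisms. For $D''$ this follows from the formulas in Lemma \ref{lem:simple}, and for $D$ from the five lemma. By Yoneda's lemma, \eqref{eq:act} gives a semilinear action of $\Gamma$ and an isomorphism $\varphi:D_{J_0}\to D_{pJ_0}$, both preserving the universal elements.

All of the following descend to some finite level $(k,m)$: the extension, $\varphi$, the action of finitely many topological generators of $\Gamma$, and the universal element $u$. At that level $u$ is a continuous map from $\pi_m^\vee$ to a finite Banach module, and it commutes with these generators. By universality, its image and $D'$ generate the module. The action of the generators therefore extends to a continuous action of $\Gamma$.

Gluing by $\varphi$ gives a coherent sheaf on the annulus $[p^kr_0,\infty)$. For $D''$, it is \eqref{eq:rank1} or it is free modulo $t^k$. So the global sections are finitely presented for $D''$, and hence for $D$. Finally, $u\in F_\alpha(\pi)(D)$ by Lemma \ref{lem:F}.
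\end{proof}

\begin{thm}\label{thm:exact}
There is an exact contravariant functor $D^\kappa$ from $\cC_{\le\kappa}$ to generalised $(\varphi,\Gamma)$-modules over $E_\infty$ such that
\[
\bH^0(\pi,C)^\kappa=\Hom_{A_J}(D^\kappa(\pi)_J,C),\qquad
F_\alpha(\pi)^\kappa=\Hom_{(\varphi,\Gamma)}(D^\kappa(\pi),-).
\]
\end{thm}

\begin{proof}
The first formula follows from Proposition \ref{prop:ext} by induction on the length, taking $u'$ universal. The second follows from Lemma \ref{lem:F}. The functor $D^\kappa$ is right exact because $\bH^0$ is left exact. It sends a surjection with irreducible kernel to an injection, hence it sends every surjection to an injection.
\end{proof}

\begin{lem}\label{lem:descent}
Suppose that $(D,u)$ represents $F_\alpha(\pi)$ over $E_\infty$ and that $hu=\kappa u$. Then $D$ descends canonically to $E$, and $F_\alpha(\pi)\simeq E_\infty(\varepsilon^\kappa)\otimes_E\Hom_{(\varphi,\Gamma)}(D,-)$.
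\end{lem}

\begin{proof}
The Galois action on $F_\alpha(\pi)$, twisted by $\varepsilon^{-\kappa}$, gives a semilinear action on $D$. Choose a finite level at which $u$ is defined and $hu=\kappa u$. For $g$ close to $1$ we have $gu=\xi'(\varepsilon(g))u=\varepsilon(g)^\kappa u$. So the twisted action is smooth, and Galois descent applies.
\end{proof}

\begin{cor}\label{cor:413}
Theorem \ref{intro:exact} holds.
\end{cor}

\begin{proof}
Let $\kappa=\mu(h)$, so that $\cC_{\mu,\alpha}\subset\cC_{\le\kappa}$. We have $h=\kappa$ on $F_\alpha(\pi'')$ by Lemma \ref{lem:simple}. We have $h=\kappa$ on $F_\alpha(\pi')$ by the hypothesis, since $h$ is the derivative of the Galois action. Hence $F_\alpha(\pi)=F_\alpha(\pi)^\kappa$.

Apply Proposition \ref{prop:ext} to the universal element of $F_\alpha(\pi')$. By Lemma \ref{lem:F}, the resulting $D$ represents $F_\alpha(\pi)$ over $E_\infty$. The endomorphism $h-\kappa$ of $D$ factors through a map $D''\to D'$, so it is zero. Lemma \ref{lem:descent} concludes.
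\end{proof}

\subsection{The fibre at a zero of $t$}

We describe this fibre by a functor to $\fg$-modules.

Fix an $E_\infty$-algebra map $\theta:A_{J_1}\to E_\infty$ with $\theta(t)=0$. Then $\theta\circ\Psi$ is a smooth generic character of $N$. On the space $\pi[\fn^\infty]$ of vectors killed by a power of $\fn$, the action of $N$ is the product of two commuting actions. One is the algebraic action integrating $\fn$. The other is smooth and commutes with $\fg$. Taking coinvariants for the smooth action, we obtain a $\fg$-module
\[
\cW(\pi)=\big(\pi[\fn^\infty]\otimes E_\infty(\theta\circ\Psi)\big)_N .
\]
The functor $\cW$ commutes with tensor products by algebraic representations of $G$.

\begin{prop}\label{prop:W}
(i) The functor $\cW$ is exact on $\cC$, and $\cW(\cF_P(M,\sigma))\simeq M\otimes\Wh(\sigma)$ naturally.

(ii) For $\pi\in\cC_{\le\kappa}$, the space $\cW(\pi)[\fn]^\kappa$ is dual to the fibre of $D^\kappa(\pi)$ at $\theta$. The Sen operator on this fibre is minus the transpose of the derivative of $\xi$.
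\end{prop}

\begin{proof}
The $A_{J_1}$-module $E_\infty$ is a filtered colimit of finitely presented quotients of $A_{J_1}/t$. So the preceding results apply to it, and $\cW(\pi)=\bH^0(\pi,E_\infty\otimes E[N])$.

For a parabolic induction, Proposition \ref{prop:cell} shows that the higher $\bH^i$ vanish for these coefficients, because $E[N]$ is $\fn_L$-acyclic. It also shows that taking germs at $1$ identifies $\bH^0$ with $E[N_P]\otimes V\otimes\Wh(\sigma)$, compatibly with equivariant differential operators. For general $M$, take a finite resolution of $M^*$ by modules $U(\fg)\otimes_{U(\fp^-)}V^*$ and direct summands of such. This gives the formula and the vanishing of the higher $\bH^i$, hence (i).

The first assertion of (ii) is Theorem \ref{thm:exact} for $C=E_\infty$. The second follows by differentiating the $\Gamma$-invariance of the universal element.
\end{proof}

\section{Representations with an action of the Weyl algebra}\label{s:weyl}

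From now on $G=\GL_n(\Qp)$. We define the category in which the construction takes place, and compute the first non-zero $\Ext$ groups in it.

\subsection{Smooth preliminaries}

We describe the block of the Steinberg representation $\St$, and the corresponding blocks of the Levi subgroups.

The elements of $\{1,\dots,n\}$ are called \emph{sites}. For $1\le c<n$, the \emph{link} $c$ joins the sites $c$ and $c+1$. Put $\chi_i=|\cdot|^{n-i}$. Let $\underline I=(I_1,I_2,\dots)$ be an ordered partition of the sites, and let $L=\prod\GL_{|I_a|}$. Let $\cB(\underline I)$ be the category of smooth representations of $L$ of finite length whose constituents occur in
\begin{equation}\label{eq:ps}
\Ind_{B^-\cap L}^L\big(\chi_{w(1)}|\cdot|^{1-n}\otimes\chi_{w(2)}|\cdot|^{2-n}\otimes\dots\otimes\chi_{w(n)}\big).
\end{equation}
Here $w$ is any ordering of the sites that lists $I_1$ first, then $I_2$, and so on. A link is a \emph{wall} if its two sites lie in different parts.

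Let $\Lambda$ be the completed path algebra of the quiver with vertices $+$ and $-$ and one arrow in each direction. Its centre is $E[[y]]$, where $y$ is the sum of the two cycles of length $2$. Let $\sP_\pm$ be the projective covers of the simple modules $\pm$.

\begin{lem}\label{lem:block}
Put $\Lambda_c=E[[y_c]]$ if $c$ is a wall, and $\Lambda_c=\Lambda$ with $y=y_c$ otherwise. Then $\cB(\underline I)$ is equivalent, compatibly with smooth $\Ext$ groups, to the category of finite length modules over $E[[y_0]]\hot\Lambda_1\hot\cdots\hot\Lambda_{n-1}$. The equivalences can be chosen with the following properties.

(i) $\Wh$ is the component at the vertex $(+,\dots,+)$, tensored with $E_\infty$.

(ii) When parabolic induction removes a wall $c$, it acts on that factor by $\sP_+\otimes_{E[[y]]}-$ if $c$ was listed before $c+1$, and by $\sP_-\otimes_{E[[y]]}-$ otherwise.

(iii) If $\chi_i$ is deformed to $\chi_i\,{\rm nr}(\exp\epsilon_i)$, then $y_c=\epsilon_c-\epsilon_{c+1}$ and $y_0=\sum\epsilon_i$.
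\end{lem}

\begin{proof}
This restates the theory of regular unramified principal series \cite{Bo,CS,Ze}. Work with the completed Iwahori--Hecke algebra. The universal deformations $i_w$ of \eqref{eq:ps} over $R=E[[\epsilon_1,\dots,\epsilon_n]]$ represent the generalised eigenspaces of the Jacquet module, so they are projective generators. Their Whittaker modules are free of rank one over $R$.

By regularity, $\Hom(i_w,i_{w'})$ is free of rank one. It is generated by the product of the rank one intertwining operators along a reduced expression. The operator exchanging two adjacent sites is an isomorphism unless they are $c$ and $c+1$. In that case it acts on Whittaker modules by a unit if it moves $c$ behind $c+1$, and by $y_c$ times a unit in the other direction.

Identify all the Whittaker modules with $R$. This identifies the endomorphism algebra of the sum of the distinct $i_w$ with the stated tensor product. Parabolic induction preserves the $i_w$ and their Whittaker modules \cite{Ro}, which gives (ii).
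\end{proof}

For $\ell\in\Z/4$, define $\Lambda$-modules
\[
U_0=+,\qquad U_1=\sP_-/y,\qquad U_2=-,\qquad U_3=\sP_+/y .
\]
For even $\ell$ there is a non-split sequence $0\to U_\ell\to U_{\ell+1}\to U_{\ell+2}\to0$. This fixes maps $U_\ell\to U_{\ell+1}$ for all $\ell$. From the projective resolutions of length one we read off the least $q$ such that $\Ext^q_\Lambda(U_\ell,U_{\ell+m})\ne0$:
\begin{equation}\label{eq:table}
\begin{array}{c|cccc}
 & m=0&m=1&m=2&m=3\\\hline
\ell\text{ even}&0&0&1&\infty\\
\ell\text{ odd}&0&0&0&\infty
\end{array}
\end{equation}
When $q$ is finite, this group is a line. When $q=0$, it is spanned by the composite of the fixed maps.

\subsection{Extension groups}

We prove a geometric lemma. The method is that of Kohlhaase \cite{Ko}, Schraen \cite{Sc} and Breuil--Qian \cite[\S4.5]{BQ}. The Weyl algebra makes the answer simpler.

Let $\sD$ be the Weyl algebra in $x_i,\partial_i$ for $1\le i\le n$, where the $x_i$ span the standard representation $V$ of $G$. There is a Lie algebra map $\mathsf m:\fg\to\sD$ given by $E_{ab}\mapsto x_a\partial_b$.

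A \emph{Weyl representation} is a sum $Z=\bigoplus_{d\in\Z}Z^{(d)}$ of objects of $\cC$, with a continuous $G$-equivariant action of $\sD$, such that $1\in\fg$ has generalised eigenvalue $d$ on $Z^{(d)}$. It is \emph{strict} if $\fg$ acts through $\mathsf m$ and $1$ acts on $Z^{(d)}$ by $d$. The graded dual $Z^\vee$ is a right module over the smash product $\cA=\sD\rtimes D(G)$, and we put
\[
\Ext^i(Z,Z')=\Ext^i_\cA(Z'^\vee,Z^\vee).
\]
Coadmissible modules are stable under extensions \cite[Lem.~2.1.1]{Br}, so $\Ext^1$ classifies extensions of Weyl representations.

In one variable, consider the simple modules $E[x]=\sD/\sD\partial$ and $E[\partial]=\sD/\sD x$. They have two non-split extensions: $E[\partial^{\pm1}]$, with quotient $E[x]$, and $E[x^{\pm1}]$, with quotient $E[\partial]$. For $0\le k\le n$ put
\[
M_k=E[\partial_1,\dots,\partial_k,x_{k+1},\dots,x_n].
\]
Its generator has weight $-\omega_k$, where $\omega_k=e_1+\dots+e_k$. Its graded pieces $M_k^{(d)}$ are simple or zero, and lie in $\mathcal O^{\fp_k}_{\rm alg}$, where $P_k$ has Levi factor $\GL_k\times\GL_{n-k}$. Let $M_k^+$, resp.\ $M_k^-$, be obtained by replacing the $(k+1)$-th factor by $E[\partial^{\pm1}]$, resp.\ $E[x^{\pm1}]$. These are the two extensions between $M_k$ and $M_{k+1}$, and they are adapted to $P_k\cap P_{k+1}$.

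For these modules $M$ we obtain strict Weyl representations $\cF_P(M,\sigma)=\bigoplus_d\cF_P(M^{(d)},\sigma)$. For a set $I$ of $k$ sites, said to be \emph{occupied}, and $\sigma\in\cB(I,I^c)$, put
\[
S_I(\sigma)=\cF_{P_k}(M_k,\sigma).
\]
It is simple if $\sigma$ is irreducible. For $i\notin I$ and $\rho\in\cB(I,\{i\},I^c\setminus i)$, the objects $\cF(M_k^\pm,\rho)$ are extensions between $S_I(\Ind\rho)$ and $S_{I\cup i}(\Ind\rho)$. We call them \emph{elementary extensions at the site $i$}.

\begin{prop}\label{prop:geom}
Let $S=S_I(\sigma)$, and let $U=\Ind^G\sigma$ be the smooth induction.

(i) Let $S'=S_{I'}(\sigma')$ and $U'=\Ind^G\sigma'$. Suppose that $\Ext^a_{\rm sm}(U,U')=0$ for $a<q$. Then $\Ext^a(S,S')=0$ for $a<q+|I\triangle I'|$, and
\[
\Ext^{q+|I\triangle I'|}(S,S')\simeq\Ext^q_{\rm sm}(U,U'),
\]
naturally in $\sigma$ and $\sigma'$.

(ii) Let $Y$ be an elementary extension at a site $i$. If $i$ has the same occupancy in $S$ and in the quotient of $Y$, then $\Ext^\bullet(S,Y)=0$.
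\end{prop}

\begin{proof}
In both cases write the target as $\cF_P(M,\tau)$, with $\tau\in\cB(\underline I')$.

\textbf{Step 1.} We construct a spectral sequence. Two results of \cite[Prop.~3.1, Lem.~6.2 and 6.3]{ST} are needed. First, $D(P^-)\otimes\wedge^\bullet\fp^-$ resolves the algebra $D^\infty(P^-)$ of smooth distributions. Second, $\Tor_{>0}^{D(P^-)}(X,D(G))=0$ if $X$ has a resolution by finite projective modules over the distribution algebra of $P^-\cap\GL_n(\Z_p)$. By the first result, the second applies to $X=(F\otimes\tau)^\vee$ for any finite-dimensional algebraic $F$.

Let $D_P=U(\fg)\otimes_{U(\fp^-)}D(P^-)$, a subalgebra of $D(G)$, and let $\cA_P=\sD\rtimes D_P$. Resolving the graded pieces of $M^*$ by generalised Verma modules, we get
\begin{equation}\label{eq:shapiro}
\cF_P(M,\tau)^\vee=(M^*\otimes\tau^\vee)\otimes^L_{D_P}D(G)=(M^*\otimes\tau^\vee)\otimes^L_{\cA_P}\cA .
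\end{equation}
Let $\mathcal U=\sD\rtimes U(\fg)$. It is free over $U(\fp^-)$, so
\[
M^*\otimes^L_{\mathcal U}\cA_P=M^*\otimes^L_{U(\fp^-)}D(P^-)=M^*\otimes D^\infty(P^-).
\]
By adjunction there is a spectral sequence
\begin{equation}\label{eq:ss}
\Ext^a_{D^\infty(P^-)}\big(\tau^\vee,\Ext^b_{\mathcal U}(M^*,S^\vee)\big)\Rightarrow\Ext^{a+b}(S,\cF_P(M,\tau)).
\end{equation}
The elements $\mathfrak x-\mathsf m(\mathfrak x)$, for $\mathfrak x\in\fg$, commute with $\sD$ and give an isomorphism $\mathcal U\simeq\sD\otimes U(\fg)$. They kill $M^*$ and $S^\vee$. Hence
\[
\Ext_{\mathcal U}^\bullet(M^*,S^\vee)=\Ext_\sD^\bullet(M^*,S^\vee)\otimes H^\bullet(\fg),
\]
with trivial action of $P^-$ on the last factor.

\textbf{Step 2.} We compute $\Tor^\sD_\bullet(M^*,S)$. Choose a $P^-$-equivariant free resolution $F_\bullet\otimes\sD\to M^*$, with each $F_b$ algebraic and finite-dimensional. Then $\Tor$ is the homology of $F_\bullet\otimes S$. The algebra $\fp^-$ acts on this complex by maps homotopic to zero, so $P^-$ acts smoothly on the homology, as in \S\ref{ss:char}. The complex consists of the sections of a complex of sheaves on $P_k^-\backslash G$, where $k=|I|$.

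Consider the stalks at a $T$-fixed point $w$. For a parabolic induction, the stalk is a space of convergent power series. Its monomials are weight vectors, and its weight spaces are polynomial. Dividing the coefficients of a series by non-zero integers that grow linearly with the degree preserves convergence. So, for $m\in\Z$, the stalk is the direct sum of $\ker(E_{ii}-m)$ and a subspace on which $E_{ii}-m$ is bijective. The stalks of $S^{(d)}$ inherit this property, since they are kernels of equivariant maps between such spaces.

The stalk of our complex is therefore quasi-isomorphic to its part of weight zero. Its homology is $\Tor^\sD_\bullet(M^*,M_k^w)\otimes\sigma$, where $M_k^w$ is $M_k$ with the variables permuted by $w$. This $\Tor$ is a tensor product over the variables. In one variable, $\Tor_\bullet(M'^*,M'')$ with $M''$ simple is:
\begin{itemize}
\item $E$ in degree $0$ if $M'=M''$;
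\item $E$ in degree $1$ if $M'$ is the other simple module;
\item zero if $M'$ is the non-split extension with quotient $M''$.
\end{itemize}
In particular, the $\Tor$ groups in $n$ variables have dimension at most one. The stabiliser of $w$ acts trivially on them, because $T$ does.

Let ${\rm gr}_wU$ be the graded pieces of the filtration of $U$ by $P^-$-orbits. We have shown that $\Tor_b^\sD(M^*,S)$ has a filtration with graded pieces $\Tor_b^\sD(M^*,M_k^w)\otimes{\rm gr}_wU$. It has countable dimension. By the open mapping theorem for spaces of compact type, the complex is strict. Hence $\Ext^b_\sD(M^*,S^\vee)$ is the linear dual of $\Tor^\sD_b(M^*,S)$.

\textbf{Step 3.} For a smooth representation $H$ of $P^-$ we have $\Ext^a_{D^\infty(P^-)}(\tau^\vee,H^*)=\Ext^a_{P^-,\rm sm}(H,\tau)$. To see this, resolve $H$ by sums of compact inductions from compact open subgroups. These are projective over $D^\infty(P^-)$, and $\tau$ is admissible.

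The characters $\chi_i$ are distinct. So, by the geometric lemma \cite[\S2.12]{BZ2}, $\Ext^\bullet_{P^-,\rm sm}({\rm gr}_wU,\tau)$ vanishes except for the orbit determined by the numbers $|I\cap I'_a|$. For that orbit it equals $\Ext^\bullet_{\rm sm}(U,\Ind^G\tau)$. In case (i), the corresponding $\Tor$ is $E$ in degree $|I\triangle I'|$. In case (ii) it is zero. We conclude with \eqref{eq:ss}.
\end{proof}

\subsection{Standard classes}

We describe the Yoneda products that will be needed.

Call $S=S_I(\sigma)$ \emph{decomposable} if $\sigma$ is a tensor product over the links, with $y_0=0$. Then $\Ind^G\sigma=\bigotimes_cU^c$ for $\Lambda$-modules $U^c$, the \emph{link modules} of $S$. Let $\deg(S,S')$ be the least degree in which $\Ext^\bullet(S,S')$ is non-zero. By Proposition \ref{prop:geom} and the K\"unneth formula, for decomposable objects it equals $|I\triangle I'|$ plus the sum over $c$ of the least degrees of $\Ext^\bullet_\Lambda(U^c,U'^c)$.

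Let $S'$ and $S''$ be decomposable. Suppose that their occupancies differ only at $i$, and that their link modules agree except at the links containing $i$. For these links, let maps $f_c:U'^c\to U''^c$ be given. Each of these links is a wall for exactly one of $S'$ and $S''$. Use its $E[[y]]$-module to define $\rho$, and so an elementary extension at $i$. Pull this extension back along the $f_c$ whose target is a wall, and push it out along the others. We obtain the \emph{standard class}
\[
\epsilon(f)\in\Ext^1(S',S''),
\]
which is natural in the data.

\begin{lem}\label{lem:comp}
Let $S$ be decomposable, with link modules $U^c$. Assume that $i$ has the same occupancy in $S$ and $S'$. Assume also that each $f_c$ induces an isomorphism of non-zero spaces $\Hom(U^c,U'^c)\to\Hom(U^c,U''^c)$. Then $\deg(S,S'')=\deg(S,S')+1$, and composition with $\epsilon(f)$ is an isomorphism between the first non-zero $\Ext$ groups.
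\end{lem}

\begin{proof}
By Proposition \ref{prop:geom}(i), the pull-back and the push-out induce isomorphisms on the first non-zero groups. By Proposition \ref{prop:geom}(ii), composition with the elementary extension is an isomorphism in all degrees.
\end{proof}

\subsection{Clifford relations}

We record the linear algebra carried by $\cW(Z)$. It is a case of the description of $\sD$-modules with normal crossings by a hypercube \cite{GGM}.

Call $Z$ \emph{separated} if it has a finite filtration whose graded pieces are of the form $S_I(\sigma)$, with no non-zero map between two different pieces. An endomorphism of such a $Z$ that vanishes on the graded pieces is zero.

A separated $Z$ is strict. Indeed, the Lie algebra action $\mathfrak x\mapsto\mathfrak x-\mathsf m(\mathfrak x)$ is nilpotent, so it kills $\mathfrak{sl}_n$. For $\mathfrak x=1$ it is an endomorphism of $Z$ vanishing on the graded pieces, and so is the nilpotent part of $\mathsf m(1)$.

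By Proposition \ref{prop:W}, $\cW(Z)$ is then a $\sD$-module of finite length with constituents among the $M_k$. Let $\Phi^k(Z)$ be its generalised weight space for $-\omega_k$. This functor is exact. On $S_I(\sigma)$ it gives $\Wh(\sigma)$ if $|I|=k$, and zero otherwise. Put
\[
a^+=\partial_{k+1}:\Phi^k\to\Phi^{k+1},\qquad a^-=x_k:\Phi^k\to\Phi^{k-1}.
\]

\begin{lem}\label{lem:cliff}
(i) We have $(a^++a^-)^2=0$. On $\Phi^k$ we have $\sum_{i\le k}x_i\partial_i=-k+a^+a^-$.

(ii) On the extension given by a standard class $\epsilon(f)$, the operator $a^++a^-$ maps the quotient to the subobject by $\pm\Wh(f)$.
\end{lem}

\begin{proof}
The only weight of $M_l$ in $\{0,-1\}^n$ is $-\omega_l$. So, on $\Phi^k$, we have $\partial_i=0$ for $i>k+1$ and $x_i=0$ for $i<k$. This gives $(a^\pm)^2=0$ and the second formula. It also gives $\sum_ix_i\partial_i=-k+a^+a^-+a^-a^+$, and the left side is $-k$ by strictness. Assertion (ii) is clear for $M_k^\pm$, and follows in general by naturality.
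\end{proof}

\section{Motzkin paths and their models}\label{s:paths}

We glue simple Weyl representations along a distributive lattice.

\subsection{Paths}

We index the simple objects and determine which pairs can interact.

A \emph{path} is an element $z\in\Z^n$ with $|z_{c+1}-z_c|\le1$ for all $c$. Paths form a lattice for the componentwise order. We write $|z|=\sum z_i$, and $\be_A$ for the indicator vector of a set $A$ of sites. Put
\[
I(z)=\{i:z_i+i\text{ is odd}\},\qquad\ell_c(z)=z_c+z_{c+1}+2c+1\in\Z/4 .
\]
Writing $1$ for an occupied site and $0$ for an empty one, the possibilities at a link are:
\[
\begin{array}{c|cccccc}
\text{sites }c,\,c+1&00&11&01&00&11&10\\\hline
z_{c+1}-z_c&-1&1&0&1&-1&0\\
\ell_c&0&0&1&2&2&3
\end{array}
\]
By Lemma \ref{lem:block}, there is a simple object $S_z$ with occupied sites $I(z)$ and link modules $U_{\ell_c(z)}$. It does not change when $z$ is shifted by an even constant. It is generic if and only if no $\ell_c(z)$ equals $2$.

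A pair of paths $(z,z+\be_i)$ is an \emph{edge}. By Lemma \ref{lem:comp}, $\Ext^1(S_z,S_{z+\be_i})$ is the line spanned by the standard class of the maps $U_\ell\to U_{\ell+1}$.

An interval $[u,w]$ is \emph{short} if $w_1-u_1\le1$ and $w_n-u_n\le1$. The objects $S_z$ for $z$ in a short interval are pairwise non-isomorphic, because $S_z$ determines the parity of $z_1$ and all the steps of $z$.

\begin{lem}\label{lem:pairs}
Let $[u,v]$ be short, with $u\ne v$ and $\deg(S_u,S_v)\le2$. Then one of the following holds.

(a) $(u,v)$ is an edge, and the degree is $1$.

(b) $v=u+\be_i+\be_k$ with $i\ne k$, both $u+\be_i$ and $u+\be_k$ are paths, and the degree is $2$.

(c) $v=u+2\be_{[a,b]}$ with $1<a\le b<n$, and the degree is $2$.
\end{lem}

\begin{proof}
Let $\delta=v-u$. Use \eqref{eq:table} with $m=\delta_c+\delta_{c+1}$. Each odd $\delta_i$ contributes $1$ to the degree.

Suppose first that all $\delta_i\le1$. Then $|\delta|\le2$. If $|\delta|=2$ and (b) fails, the two sites form a link with $\ell_c(u)$ even, and the degree is $3$.

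Otherwise, let $[a,b]$ be a maximal segment on which $\delta\ge2$. It contains neither $1$ nor $n$. At each of the two boundary links, the values of $\delta$ are $\{0,2\}$, $\{1,2\}$ or $\{1,3\}$. The first case contributes $1$, the second gives degree $\infty$, and the third gives two odd sites. So both links are of the first kind, and nothing else contributes. This is (c).
\end{proof}

We call the intervals in (c) \emph{exceptional}, of \emph{range} $[a,b]$.

A \emph{model} of a convex subset $\Sigma$ of a short interval is a Weyl representation $Z$ with the following properties:
\begin{itemize}
\item its constituents are the $S_z$ for $z\in\Sigma$, each occurring once;
\item every upper subset of $\Sigma$ is the set of constituents of a subobject;
\item the subquotient attached to each edge is non-split.
\end{itemize}
A model is separated. For a convex subset $\Sigma'\subset\Sigma$, the corresponding subquotient $Z_{\Sigma'}$ is a model of $\Sigma'$.

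\subsection{Existence of models}

We show that only exceptional intervals can obstruct the construction, and then that they do not.

Let $[u,w]$ be short with $u\ne w$, and let $A=\{i:u+\be_i\in[u,w]\}$. Every $u+\be_{A'}$ with $A'\subset A$ is a path. These paths form the \emph{cube} of $u$.

\begin{lem}\label{lem:add}
(i) Let $\Theta$ be a lower subset of $[u,w]$ containing the cube of $u$, and let $Z$ be a model of $\Theta\setminus\{u\}$. Then $\dim\Ext^1(S_u,Z)\le1$, and every non-zero class gives a model of $\Theta$.

(ii) An upper subset of a short interval has at most one model, up to isomorphism.

(iii) In (i), the group is non-zero if every exceptional interval $[u,v]\subset\Theta$ has a model. Hence an upper subset of a short interval has a model if all its exceptional intervals do.
\end{lem}

\begin{proof}
(i) By Lemma \ref{lem:pairs}, a class is determined by its components $\zeta_i\in\Ext^1(S_u,S_{u+\be_i})$, for $i\in A$. Let $\eta_{A'}^k$ be the class in $Z$ of the edge from $u+\be_{A'}$ to $u+\be_{A'}+\be_k$. For $i\neq k$ we must have
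\begin{equation}\label{eq:square}
\eta_i^k\zeta_i+\eta_k^i\zeta_k=0 .
\end{equation}
By Lemma \ref{lem:comp}, both compositions are isomorphisms onto the line $\Ext^2(S_u,S_{u+\be_i+\be_k})$. This proves (i).

(ii) Remove a minimal element $u'$ of the subset. A model is the amalgam, over $Z_{(u',w]}$, of $Z_{[u',w]}$ and a model of the smaller set. So (ii) follows from (i) by induction.

(iii) Fix $o\in A$ and $\zeta_o\ne0$, and define the other $\zeta_i$ by \eqref{eq:square} for the pairs $\{o,i\}$. For $i,k\neq o$, the square relations that hold in $Z$ give
\[
\eta_{ik}^o(\eta_i^k\zeta_i+\eta_k^i\zeta_k)
=-\eta_{io}^k\eta_i^o\zeta_i-\eta_{ko}^i\eta_k^o\zeta_k
=(\eta_{io}^k\eta_o^i+\eta_{ko}^i\eta_o^k)\zeta_o=0 .
\]
Composition with $\eta_{ik}^o$ is injective by Lemma \ref{lem:comp}. So \eqref{eq:square} holds for all pairs.

Now lift the class $(\zeta_i)$, adding the elements $v$ of $\Theta$ in order of increasing $|v|$. At $v$, the obstruction is the image of the class under
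\[
\Ext^1(S_u,Z_{(u,v)})\to\Ext^2(S_u,S_v).
\]
The target is zero except in cases (b) and (c) of Lemma \ref{lem:pairs}. In case (b) the obstruction is the left side of \eqref{eq:square}. In case (c), the hypothesis and (ii) show that $\Ext^1(S_u,Z_{(u,v]})\ne0$. By (i) this group maps onto $\Ext^1(S_u,Z_{(u,v)})$, so the obstruction vanishes.
\end{proof}

\begin{thm}\label{thm:model}
Every short interval has a model, unique up to isomorphism.
\end{thm}

\begin{proof}
By Lemma \ref{lem:add}, it suffices to treat an exceptional interval $[u,v]$ of range $[a,b]$. We argue by induction on $b-a$.

\textbf{Step 1: the case $a=b$.} Both links containing $a$ are walls for $u+\be_a$. So the product of the two standard classes factors through the product of the two elementary extensions $\cF(M_k^\pm,\rho)$, for one and the same $\rho$.

In one variable, $E[\partial^{\pm1}]$ and $E[x^{\pm1}]$ glue to the length three modules $\sD/\sD\partial x\partial$ and $\sD/\sD x\partial x$. Put the relevant one in position $k+1$. The nilpotent part $\nu$ of $x_{k+1}\partial_{k+1}$ is an endomorphism of the resulting $\sD$-module. Let $P=P_k\cap P_{k+1}$. On the restricted dual, the action of $\fp^-$ integrates to $P^-$: it is an algebraic action multiplied by $g\mapsto\exp(\log(g_{k+1,k+1})\nu)$, for any branch of the logarithm. So the product of the two extensions vanishes over $\cA_P$. By \eqref{eq:shapiro} it vanishes over $\cA$, and a model exists.

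From now on $a<b$. For a path $u$, the vector $v=u+2\be_{[a,b]}$ is a path exactly when
\begin{equation}\label{eq:lock}
u_{a-1}=u_a+1,\qquad u_{b+1}=u_b+1 .
\end{equation}

\textbf{Step 2: moving the interval.} Let $u$ and $u'=u+\be_A$ be paths satisfying \eqref{eq:lock}. Here $A$ is either a single site outside $\{a-1,a,b,b+1\}$, or $A=\{c,c+1\}$ with $c\in\{a-1,b\}$. Put $v'=v+\be_A$. We show that if $[u',v']$ has a model, then so does $[u,v]$.

The interval $[u,v']$ is short. Its exceptional subintervals other than $[u,v]$ and $[u',v']$ have smaller range. By Lemma \ref{lem:add}, there is a model $Z$ of $(u,v']$, and a non-zero class in $\Ext^1(S_u,Z/Y)$, where $Y=Z_{[v,v']}$. It suffices to prove that $\Ext^2(S_u,Y)=0$. The class then lifts and gives a model of $[u,v']$, hence of $[u,v]$.

If $A$ is a single site, $Y$ is an edge. The vanishing follows from Lemma \ref{lem:comp}, since $\deg(S_u,S_v)=2$.

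If $A=\{c,c+1\}$, then $[v,v']=\{v,v_1,v'\}$ is a chain. Put $\ell=\ell_c(u)$, which is even. The values of $\ell_c$ along the chain are $\ell+2$, $\ell+3$ and $\ell$. The sequence $0\to U_{\ell+2}\to U_{\ell+3}\to U_\ell\to0$ at the link $c$ gives a sequence $0\to S'\to S''\to S_u\to0$. By \eqref{eq:table}, the degrees are:
\[
\begin{array}{c|ccc}
&S_v&S_{v_1}&S_{v'}\\\hline
S'&1&2&4\\
S''&\infty&2&3
\end{array}
\]
By Lemma \ref{lem:comp}, the maps $\Ext^1(S',S_v)\to\Ext^2(S',S_{v_1})$ and $\Ext^2(S'',S_{v_1})\to\Ext^3(S'',S_{v'})$ are injective. Hence $\Ext^1(S',Y)=\Ext^2(S'',Y)=0$, and so $\Ext^2(S_u,Y)=0$.

Now merge the sites $a-1,a$ and the sites $b,b+1$. This identifies the paths satisfying \eqref{eq:lock} with the paths on $n-2$ sites, and our moves with edges. Two comparable paths are joined by a chain of edges: among the sites where they differ, raise one at which the smaller path is lowest. We may also shift by even constants. So it is enough to construct a model for one $u$ satisfying \eqref{eq:lock}.

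\textbf{Step 3: a particular interval.} Take $u_i=2-i$ for $i\le b$, and $u_i=4-i$ for $i>b$. All sites are empty in $u$ and in $v$. All the $\ell_c$ are $0$, except that $\ell_b(u)=2$ and $\ell_{a-1}(v)=2$. Put
\[
u^-=u-\be_{b+1},\qquad v^+=v+\be_{a-1},\qquad\Sigma=[u^-,v^+].
\]
The paths $u^-$ and $v^+$ are generic, with occupied sites $\{b+1\}$ and $\{a-1\}$. Every generic path of $\Sigma$ has exactly one occupied site, because $\Sigma$ lies in the interval $\Sigma_1$ of Lemma \ref{lem:generic} below. The only exceptional interval of range $[a,b]$ in $\Sigma$ is $[u,v]$, and the others have smaller range.

By Lemma \ref{lem:add}, $\Sigma\setminus\{u^-,u\}$ has a model $Z_1$. Put $Y_1=(Z_1)_{\{v,v^+\}}$. By the same lemma, applied twice, $Z_1/Y_1$ extends to a model $\overline Z$ of $\Sigma\setminus\{v,v^+\}$.

Let $S$ be the object with no occupied site, with link module $U_3$ at $a-1$ and $U_0$ elsewhere. It is an extension of $S_\emptyset(\St)$ by $S_v$. Let $Y$ be the standard extension of $S$ by $S_{v^+}$. It contains $Y_1$, with quotient $S_\emptyset(\St)$. Both $S$ and $S_{v^+}$ have link module $U_3$ at $a-1$. So, by \eqref{eq:table},
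\[
\Ext^\bullet(S_u,Y)=\Ext^\bullet(S_{u^-},Y)=0 .
\]
Let $Z_2$ be the amalgam of $Z_1$ and $Y$ over $Y_1$, so that $Z_2/Y=Z_1/Y_1$. By the vanishing above, $\overline Z$ lifts to an extension $Z$ of $\overline Z_{\{u^-,u\}}$ by $Z_2$. This $Z$ is multiplicity free, hence separated.

We have $\Phi^2(Z)=0$, so $a^+a^-=0$ on $\Phi^1(Z)$ by Lemma \ref{lem:cliff}(i). By Lemma \ref{lem:cliff}(ii), $a^+$ is injective on the line $\Phi^0(Z)=\Phi^0(Y)$. Hence $a^-=0$ on $\Phi^1(Z)$.

The constituents of $Z/Z_1$ are $S_{u^-}$, $S_u$ and $S_\emptyset(\St)$. Suppose that the extension of $S_u$ by $S_\emptyset(\St)$ in it is non-split. Then it is the object $S'$ with no occupied site, with link module $U_1$ at $b$ and $U_0$ elsewhere. The class of $Z/Z_1$ in the line $\Ext^1(S_{u^-},S')$ is a non-zero multiple of the standard class. This gives $a^-\neq0$, a contradiction.

So that extension splits, and the class in $\Ext^1(S_u,Z_2)$ given by $Z$ comes from $Z_1$. Thus the obstruction in $\Ext^2(S_u,Y_1)$ to lifting the class given by $\overline Z$ vanishes. We obtain a model of $[u,v^+]$, and hence of $[u,v]$.
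\end{proof}

\subsection{The lattice of an exterior power}

We define the interval used for the root $\alpha=e_j-e_{j+1}$.

For $1\le j\le n-1$, let $\Sigma_j$ be the set of paths with
\[
z_1\in\{1,2\},\qquad z_n\in\{2j-n+1,\,2j-n+2\}.
\]
It is a short interval.

\begin{lem}\label{lem:generic}
(i) The map $z\mapsto I(z)$ is a bijection from the generic paths of $\Sigma_j$ to the sets of $j$ sites. Write $I\mapsto z^I$ for its inverse. Then $z^I\le z^{I'}$ if and only if $|I\cap[1,i]|\le|I'\cap[1,i]|$ for all $i$.

(ii) Fix $c$, and consider the paths of $\Sigma_j$ with $\ell_c\ne0$ and $\ell_{c'}\ne2$ for all $c'\ne c$. They form the disjoint union of the squares $[z^I,z^I+\be_c+\be_{c+1}]$, over the $I$ with $c\notin I$ and $c+1\in I$.
\end{lem}

\begin{proof}
(i) Let $o_i\in\{0,1\}$ be the occupancy of the site $i$. In $\Sigma_j$ we have $z_1=1+o_1$ and $z_n=2j-n+2-o_n$. A path is generic if and only if $z_{c+1}-z_c=o_c+o_{c+1}-1$ for all $c$. This means that
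\[
z_i=2-i+|I\cap[1,i-1]|+|I\cap[1,i]|,
\]
and the condition at $i=n$ reads $|I|=j$. The description of the order follows from this formula.

(ii) If $\ell_c$ is odd, the path is generic, and is the first or last vertex of such a square. If $\ell_c=2$, lower the higher of the two sites $c$ and $c+1$. The table of links shows that the result is a generic path of $\Sigma_j$ with $\ell_c=1$. The converse is read from the same table.
\end{proof}

When $c\notin I$ and $c+1\in I$, we write $cI$ for the set obtained from $I$ by replacing $c+1$ by $c$. Then $z^{cI}=z^I+\be_c+\be_{c+1}$.

\section{The functors $F_\alpha$ and $\Ext^1$ in the Steinberg case}

We prove Theorem \ref{intro:main}. Both sides of (i) and (ii) behave in the same way under twisting by a smooth character. So we may assume that $\pi^\infty(W)=\St$. The semistable module of $\mathcal D$ then has a basis $f_1,\dots,f_n$ with $\varphi f_i=\chi_i(p)f_i$, $Nf_{i+1}=f_i$ and $Nf_1=0$. Fix $\alpha=e_j-e_{j+1}$, put $r=\binom nj$, and let $Z$ be the model of $\Sigma_j$.

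By Lemma \ref{lem:generic}(i), $\cW(Z)$ has length $r$ and all its constituents are $M_j$. Since $\Ext^1_\sD(M_j,M_j)=0$, we get
\begin{equation}\label{eq:WZ}
\cW(Z)\simeq M_j^{\oplus r}\otimes E_\infty .
\end{equation}

\subsection{The monodromy operator}\label{ss:wall}

We compute the $(\varphi,\Gamma)$-module of $Z^{(-j)}$. We read the monodromy from the Sen operator of a deformation, in the spirit of the formula of Colmez--Greenberg--Stevens \cite{Co}.

We have $M_0^{(-j)}=M_n^{(-j)}=0$ and $M_j^{(-j)}=L(-\omega_j)$. For the other $k$, the highest weight of $M_k^{(-j)}$ is
\[
-\omega_j-\sum_{k<i\le j}(e_k-e_i)\quad(k<j),\qquad
-\omega_j-\sum_{j<i\le k}(e_i-e_{k+1})\quad(k>j).
\]
These weights are linked to $-\omega_j$, which lies on the wall of $\alpha$. Their values on $h$ are smaller than $\kappa_0=-\omega_j(h)$.

For a separated $Y$ we can therefore put $D(Y)=D^{\kappa_0}(Y^{(-j)})$. This is exact in $Y$, and kills $S_I(\sigma)$ for $|I|\ne j$. By d\'evissage, $\cW(Y^{(-j)})[\fn]^{\kappa_0}=\Phi^j(Y)$. By Proposition \ref{prop:W}(ii) and Lemma \ref{lem:cliff}(i), the fibre of $D(Y)$ is $\Phi^j(Y)^*$, with Sen operator
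\begin{equation}\label{eq:sen}
j-{}^t(a^+a^-).
\end{equation}

\begin{prop}\label{prop:wall}
Over $E_\infty$ we have $D(Z)\simeq\wedge^j\mathcal D^\vee\otimes\R((\omega_j)_\xi|\cdot|^s)$, and $h$ acts on $D(Z)$ by $\kappa_0$.
\end{prop}

\begin{proof}
\textbf{Step 1: the shape of $D(Z)$.} By \eqref{eq:rank1}, $D(S_z)=0$ for $z\in\Sigma_j$ unless $z=z^I$, and then
\[
D(S_{z^I})=\R(\delta_I),\qquad\delta_I=(\omega_j)_\xi|\cdot|^s\prod_{i\in I}\chi_i^{-1}.
\]
So $D(Z)$ is free of rank $r$. By \eqref{eq:WZ}, $h-\kappa_0$ vanishes on the fibres at all $\theta$. It therefore maps $D(Z)$ into $tD(Z)$, and it is zero because $\Hom(\R(\delta_I),t\R(\delta_{I'}))=0$.

By \eqref{eq:sen}, the Sen operator is the scalar $j$. So $D(Z)$ is Hodge--Tate with a single weight, hence de Rham. It is semistable, as it is a de Rham successive extension of crystalline modules. By \cite[Thm.~A]{Be}, it is determined by its $(\varphi,N)$-module.

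The filtration of $Z$ by $|z|$ has semisimple graded pieces, and $\delta_I(p)$ determines $|z^I|$. So the $(\varphi,N)$-module has an eigenbasis $(v_I)$, compatible with all the subobjects attached to upper sets. By Lemma \ref{lem:generic}(i) and the relation $N\varphi=p\varphi N$,
\[
Nv_{I'}=\sum_{cI=I'}N_{I,c}\,v_I
\]
for some scalars $N_{I,c}$. We will prove that
\begin{equation}\label{eq:N}
N_{I,c}\ne0,\qquad N_{I,c}\,N_{cI,c'}=N_{I,c'}\,N_{c'I,c},
\end{equation}
the second identity holding whenever $cI$ and $c'I$ are both defined and $c\ne c'$. In a distributive lattice, any two maximal chains of an interval are related by such squares. So \eqref{eq:N} lets us rescale the $v_I$ to make all the $N_{I,c}$ equal to $-1$. This is the monodromy of $\wedge^j\mathcal D^\vee$ in the basis $\bigwedge_{i\in I}f_i^*$, and the proposition follows.

\textbf{Step 2: deforming a cube.} Fix $I$, and let $K=\{c\}$ or $K=\{c,c'\}$ be as in \eqref{eq:N}. The links of $K$ are disjoint. Let $A$ be the set of their sites, let $\square$ be the cube $[z^I,z^I+\be_A]$, and put
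\[
R=E[y_c:c\in K]/(y_c^2:c\in K),
\]
with maximal ideal $\mathfrak m$. For $z\in\square$, define $\widetilde S_z$ by changing the link module of $S_z$ at each $c\in K$. It becomes $\sP_-/y^2$ if $\ell_c(z)\in\{1,2\}$, and $\sP_+/y^2$ if $\ell_c(z)=3$. There are surjections $\widetilde S_z\to S_z$.

The identity of $\sP_-/y^2$ and the map induced by $\sP_-\hookrightarrow\sP_+$ lift the maps $U_1\to U_2\to U_3$. They give $R$-linear standard classes along the edges of $\square$. For $z\le z'$, both $\deg(\widetilde S_z,\widetilde S_{z'})$ and $\deg(\widetilde S_z,S_{z'})$ equal $|z'-z|$. The first non-zero groups are free of rank one, over $R$ and over $E$ respectively. Lemma \ref{lem:comp} applies along all edges.

The proof of Lemma \ref{lem:add} now gives a successive extension $\widetilde Z$ of the $\widetilde S_z$, with a subobject for each upper set, whose edges are standard classes multiplied by units of $R$. Each time a vertex $z$ is added, two further properties persist.
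\begin{itemize}
\item The new class is determined by its edge components. So the action of $R$ extends to the new object, uniquely.
\item The group $\Ext^1(\widetilde S_z,Z_{\{z'\in\square:\,z'>z\}})$ has dimension at most one. It contains the non-zero images of the classes defining $\widetilde Z$ and $Z$. So the surjections $\widetilde S_z\to S_z$ glue, after rescaling.
\end{itemize}
We obtain a separated object $\widetilde Z$ with an action of $R$, and a surjection $\widetilde Z\to Z_\square$. This surjection kills $\mathfrak m\widetilde Z$, because it does so on the graded pieces.

Each $\Wh(\widetilde S_z)$ is free of rank one over $R\otimes E_\infty$. The operator $a^++a^-$ strictly raises the filtration by $|z|$. Write its leading part as $\sum_{i\in A}a_i$, where $a_i$ is the component along the edges in direction $i$. By Lemma \ref{lem:cliff}(i), the $a_i$ anticommute. By Lemma \ref{lem:cliff}(ii), from a vertex with $\ell_c=1$ the product $a_ca_{c+1}$ is $y_c$ times a unit. Indeed $\sP_-\to\sP_+$ is multiplication by $y$ at the vertex $+$, and the other maps involved are isomorphisms there.

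\textbf{Step 3: proof of \eqref{eq:N}.} Consider a face of $\square$ going from $z^{I_1}$ to $z^{cI_1}$. By \eqref{eq:rank1} and Lemma \ref{lem:block}(iii), the functor $D$ sends the corresponding subquotient of $\widetilde Z$ to an extension
\[
0\to\R_R(\widetilde\delta_{I_1})\to\widetilde D\to\R_R(\widetilde\delta_{cI_1})\to0,
\qquad\widetilde\delta_{I_1}/\widetilde\delta_{cI_1}=|\cdot|\,{\rm nr}(1+y_c).
\]
Fix a basis of each of these rank one modules, to be used for all faces.

The module $\R(|\cdot|)$ has $H^0=H^2=0$ and $\dim H^1=1$ \cite{Li}. This $H^1$ is spanned by the semistable extension with $N=1$. Hence $H^1(\R_{E[y]/y^2}(|\cdot|\,{\rm nr}(1+y)))$ is free of rank one, and its formation commutes with base change. Fix a generator lifting the extension with $N=1$. The off-diagonal entry of its Sen operator at $\theta$ vanishes modulo $y$, so it equals $gy$ for a constant $g$.

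The class of $\widetilde D$ is $n_{I_1,c}$ times this generator, for some $n_{I_1,c}\in R\otimes E_\infty$. The module of the same face of $Z$ is $\widetilde D[\mathfrak m]\simeq\widetilde D/\mathfrak m\widetilde D$. So $n_{I_1,c}\equiv N_{I_1,c}$ modulo $\mathfrak m$, in the bases we have fixed. By \eqref{eq:sen}, on this face
\[
g\,y_c\,n_{I_1,c}=-a_ca_{c+1}.
\]
The right side is $y_c$ times a unit. Hence $g\ne0$ and $N_{I_1,c}\ne0$.

When $K=\{c,c'\}$, the operators $a_ca_{c+1}$ and $a_{c'}a_{c'+1}$ commute. Therefore
\[
g^2\,y_cy_{c'}\,(n_{I,c}\,n_{cI,c'}-n_{I,c'}\,n_{c'I,c})=0 .
\]
The annihilator of $y_cy_{c'}$ is $\mathfrak m$, and \eqref{eq:N} follows.
\end{proof}

\subsection{The de Rham complex}

We find $r$ copies of $\St$ in the cohomology of a complex built from $Z$.

For a strict Weyl representation $Y$, or for one of the $\sD$-modules of \S\ref{s:weyl}, put $\Omega^m(Y)=\wedge^mV\otimes Y^{(-m)}$. Write $dx_i$ for the basis of $V$ in the first factor, and $\iota_i$ for the dual contractions. The operators
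\[
d=\sum_idx_i\wedge\partial_i,\qquad\iota=\sum_ix_i\iota_i
\]
are equivariant, and $d^2=\iota^2=d\iota+\iota d=0$. Let $H^m(Y)$ be the cohomology of $d$, and put
\[
Q(Y)=\Omega^j(Y)/\big(d\Omega^{j-1}(Y)+\iota\Omega^{j+1}(Y)\big).
\]
There is a natural map $H^j(Y)\to Q(Y)$. These constructions commute with $\cW$.

\begin{lem}\label{lem:dR}
The complex $\Omega^\bullet(M_k^+)$ is acyclic for $d$. The cohomology $H^\bullet(M_k)$ is the trivial module $E$, in degree $k$. There is an exact sequence
\[
0\to H^j(M_j)\to Q(M_j)\xrightarrow{\ d\iota\ }\Omega^j(M_j).
\]
\end{lem}

\begin{proof}
The first assertion holds because $\partial_{k+1}$ is bijective on $M_k^+$. The part of weight zero of $\Omega^\bullet(M_k)$ is the line spanned by $dx_1\wedge\dots\wedge dx_k\otimes1$.

For a weight $\nu\ne0$ that occurs, the weight space is, up to a shift, an exterior algebra on generators $b_i$, indexed by the $i$ with $\nu_i\ne0$. On it, $d$ is multiplication by $\sum\nu_ib_i$, and $\iota$ is contraction with $\sum b_i^*$. This vector and this covector are non-zero, and they pair to $\sum\nu_i=0$. Hence $d$ is acyclic on this weight space, and $\ker(d\iota)={\rm im}\,d+{\rm im}\,\iota$ there.
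\end{proof}

\begin{prop}\label{prop:H}
The representation $H^j(Z)$ contains $\St^{\oplus r}$, and the quotient has no generic constituent.
\end{prop}

\begin{proof}
Filter $Z$ by $|z|$. By Lemma \ref{lem:dR}, the first page of the resulting spectral sequence is $\bigoplus_z\bigotimes_cU_{\ell_c(z)}$, the term $z$ being in degree $|I(z)|$. Along an edge that fills a site, the first differential is a non-zero multiple of the standard map, since $\Omega^\bullet(M_k^+)$ is acyclic. Along the other edges it is zero, for reasons of degree.

By Cartan's formula, $\fg$ kills $H^j(Z)$. So $H^j(Z)$ is smooth and lies in the block of $\St$. A scalar matrix $a$ acts on $Z^{(d)}$ by $a^d$, because it does so on the graded pieces and $Z$ is separated. Hence $y_0=0$ on $H^j(Z)$.

Consider the component at the vertex with $-$ at the link $c$ and $+$ elsewhere. The paths that contribute to it are those of Lemma \ref{lem:generic}(ii), and each contributes a line. They all have $j-1$ occupied sites outside $\{c,c+1\}$, so no edge joins two different squares. In each square, the two edges that fill the site $c$ pair up the four vertices, and they induce isomorphisms on this component. So this component of $H^\bullet(Z)$ is zero.

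This holds for every $c$. The component of $H^j(Z)$ at $(+,\dots,+)$ is therefore a submodule, killed by all the $y_c$. So it is a direct sum of copies of $\St$. There are $r$ copies, by \eqref{eq:WZ} and Lemma \ref{lem:dR}.
\end{proof}

\subsection{End of the proof}\label{ss:end}

We define $\pi^\alpha$ and check (i) and (ii).

Let ${\rm pr}_\nu$ be the projection onto the generalised infinitesimal character of $L(\nu)$, and put
\[
\sT={\rm pr}_\mu\circ(V_\mu\otimes-)\circ{\rm pr}_0 .
\]
This is an exact functor, on $\cC$ and on $\fg$-modules, and it commutes with $\cW$. We have $\sT(\St)=\palg$.

The module $\sT\Omega^j(M_j)$ is the translation of $L(-\omega_j)$ out of the wall. By \cite[\S7.14]{Hu}, its socle and cosocle are both $L(s_\alpha\cdot\mu)$. This constituent has multiplicity $2$, and $L(\mu)$ has multiplicity $1$.

The endomorphism $d\iota$ of this module has square zero. It is non-zero, since otherwise $L(\mu)$ would be a quotient, by Lemma \ref{lem:dR}. So its image has socle and cosocle $L(s_\alpha\cdot\mu)$, and contains this constituent once. The image is therefore simple, and Lemma \ref{lem:dR} gives an exact sequence
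\begin{equation}\label{eq:Q}
0\to L(\mu)\to\sT Q(M_j)\to L(s_\alpha\cdot\mu)\to0 .
\end{equation}
It does not split, because the middle term has simple cosocle.

Put $\widetilde\pi=\sT Q(Z)$. Proposition \ref{prop:H} gives a map $\palg^{\oplus r}\to\widetilde\pi$. By \eqref{eq:WZ} and \eqref{eq:Q}, it is injective after applying $\cW$, hence injective. We define
\[
\pi^\alpha=\widetilde\pi/\palg^{\oplus r}.
\]
It is admissible of finite length, and depends only on $\mu$, $W$ and $\alpha$.

\begin{thm}\label{thm:main}
The representation $\pi^\alpha$ lies in $\cC_{\mu,\alpha}$ and satisfies (i) and (ii) of Conjecture \ref{conj}.
\end{thm}

\begin{proof}
\textbf{Step 1: assertion (i).} By \eqref{eq:WZ}, $\cW(\widetilde\pi)$ is a sum of $r$ copies of \eqref{eq:Q}. So $\widetilde\pi$ and $\pi^\alpha$ lie in $\cC_{\mu,\alpha}$. Let $\kappa=\mu(h)$. By Lemma \ref{lem:simple} and left exactness, $F_\alpha=F_\alpha^\kappa$ on this category.

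Let $v_\mu$ be a highest weight vector of $V_\mu$. Tensoring with $v_\mu\otimes dx_1\wedge\dots\wedge dx_j$ and projecting gives a $B$-equivariant map $Z^{(-j)}\otimes(\mu+\omega_j)\to\widetilde\pi$. By Proposition \ref{prop:wall}, it induces
\[
f:D^\kappa(\widetilde\pi)\longrightarrow D(Z)\otimes\R((\mu+\omega_j)_\xi^{-1})\simeq\Delta_\alpha\otimes E_\infty .
\]
Since \eqref{eq:Q} does not split, the $\fn$-invariants of $\sT Q(M_j)$ form the line of weight $\mu$. This line is the image of the highest weight line of $M_j^{(-j)}$. By Proposition \ref{prop:W}(ii), $f$ is an isomorphism on the fibres at all $\theta$.

A generalised $(\varphi,\Gamma)$-module is, as an $\R$-module, a sum of copies of $\R$ and of modules $\R/t^k$ \cite[Prop.~4.1]{Li}. So it is zero if these fibres are. Hence $f$ is surjective. Its target is free, so its kernel also has zero fibres, and $f$ is an isomorphism. In particular $h=\kappa$ on $D^\kappa(\widetilde\pi)$.

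By Theorem \ref{thm:exact}, $D^\kappa(\pi^\alpha)$ is the kernel of a surjection from the free module $D^\kappa(\widetilde\pi)$ of rank $r$ onto $D^\kappa(\palg)^{\oplus r}$. The latter is free of rank $r$ modulo $t^{k_\alpha}$. So
\[
D^\kappa(\pi^\alpha)=t^{k_\alpha}\Delta_\alpha\otimes E_\infty .
\]
Two $(\varphi,\Gamma)$-modules over $E$ that become isomorphic over $E_m$ are already isomorphic. Lemma \ref{lem:descent} therefore gives (i).

\textbf{Step 2: assertion (ii).} By Corollary \ref{cor:413}, $F_\alpha$ is representable on every extension of $\pi^\alpha$ by $\palg$, and $D_\alpha$ induces a linear map $\mathcal E_\alpha$ on $\Ext^1$. Its target has dimension $r$ by \eqref{eq:dR}.

Push $\widetilde\pi$ out along a non-zero map $\palg^{\oplus r}\to\palg$. The result $\pi$ is a quotient of $\widetilde\pi$. So $D_\alpha(\pi)\subset\Delta_\alpha$ has no torsion, and $\mathcal E_\alpha(\pi)\ne0$. Thus $\mathcal E_\alpha$ has rank at least $r$. It remains to show that $\dim\Ext^1_G(\pi^\alpha,\palg)\le r$.

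Let $\Pi=\sT\Omega^j(Z)$. It is a direct summand of $F\otimes Z^{(-j)}$, where $F=V_\mu\otimes\wedge^jV$. We have
\[
\Ext^1_G(F\otimes Z^{(-j)},\palg)=\Ext^1_G(Z^{(-j)},F^*\otimes\palg)=0,
\]
because the infinitesimal character of $Z^{(-j)}$ is singular, while those of $F^*\otimes\palg$ are regular. Hence $\Ext^1_G(\pi^\alpha,\palg)$ is a quotient of $\Hom_G(\ker(\Pi\to\pi^\alpha),\palg)$.

The dimension of this space is at most the multiplicity of $\palg$ in $\Pi$. That multiplicity is at most the multiplicity of $L(\mu)$ in $\cW(\Pi)=\sT\Omega^j(M_j)^{\oplus r}\otimes E_\infty$, which is $r$.
\end{proof}

\end{document}
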